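\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{obstruction}{Obstruction}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jw}[1]{f^{(#1)}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}

\title[Finiteness below index 6]{Finiteness of subfactor standard invariants below index 6, from the graph planar algebra embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Apart from Temperley-Lieb, only finitely many standard invariants occur for irreducible subfactors with index strictly between 4 and 6. Neither endpoint can be included. The main tool is an inequality in the graph planar algebra which limits the depth of the principal graph.
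\end{abstract}

\maketitle

At every index above 4 there is a $II_1$ subfactor whose standard invariant is Temperley-Lieb, with principal graph $A_\infty$ \cite{Po95}. Other standard invariants of small index are rare. Their enumeration began with Haagerup \cite{Ha}, reached index 5 in the work surveyed in \cite{JMS}, and reached index $5\frac14$ in \cite{AMP}. The 1-supertransitive case is known up to index $6\frac15$, except for composite subfactors of index 6 \cite{LMP}. These classifications generate candidate principal graphs and remove infinite families of them using obstructions, such as those of \cite{Jo,Sn,Pe,Mo} and the number theoretic ones of \cite{CMS,CG}. Each increase in the index produces new families, and the method gives no reason in advance for the final list to be finite. At index 6 the list is infinite, since every finite quotient of $\bbZ/2 * \bbZ/3$ in which the two factors embed gives an example \cite{BH}.

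In this paper we prove that the list is finite all the way up to index 6.

\begin{mainthm}
Apart from Temperley-Lieb, there are only finitely many standard invariants of irreducible $II_1$ subfactors with index in $(4,6)$. They all have finite depth, except for the Fuss-Catalan planar algebra $A_3*A_4$ and its dual at index $3+\sqrt5$.

Both statements remain true in the range $(4,6\frac15]$, if we omit the subfactors of index exactly $6$ which have a proper intermediate subfactor.
\end{mainthm}

(There is no hypothesis of hyperfiniteness, amenability or supertransitivity. The affine $D$ series shows that index 4 cannot be included either.)

For example, outside a finite set of index values in $(4,6)$, every irreducible subfactor has principal graph $A_\infty$. Combined with \cite{Po94}, the theorem also shows that the hyperfinite factor has only finitely many irreducible amenable subfactors in this range, up to conjugacy. We do not determine the finite list, and our bound on the supertransitivity of its members is not explicit.

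The starting point is Morrison's note \cite{Mo}. It embeds a lowest weight vector in the graph planar algebra and studies its coefficients on loops near the first branch point. We study the same vector on loops arbitrarily far from the branch point. There the graph is unknown and the equations cannot be solved, but they still imply an inequality.

To state the result, write the index as $\delta^2$ with $\delta=q+q^{-1}$ and $q>1$, and put $[k]=(q^k-q^{-k})/(q-q^{-1})$ and $\{k\}=q^k+q^{-k}=[k+1]-[k-1]$. Suppose that the subfactor has supertransitivity exactly $n-1\geq 2$. Let the vertices at depth $n$ of the principal graph have dimensions $d_i$, and be joined to depth $n-1$ by $m_i$ edges. Put
\begin{equation}
\label{eq:imbalance}
a=\sum_i m_i^2-1,\qquad I_+=\frac1a\Big([n+1]\sum_i \frac{m_i^3}{d_i}-(a+1)^2\Big),
\end{equation}
and define $I_-$ in the same way from the dual graph. We call $I_\pm$ the imbalances. At a triple point where the two dimensions have ratio $r$, the imbalance is $r+r^{-1}-2$.

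\begin{obstruction}
If $\{n-1\}(I_++I_-)+4\sqrt{I_+I_-}<8[n-1]^2/[n]$, then the subfactor has finite depth.
\end{obstruction}

This holds at every index, and Proposition \ref{prop:depth} gives a sharper form with an explicit bound on the depth. The closest earlier result is the principal graph stability theorem of Popa \cite{Po95} and Bigelow-Penneys \cite{BP}, which deduces finite depth when the graphs neither split nor merge at some depth. Here nothing is assumed about the graphs beyond depth $n$.

The proof of the theorem has three steps.
\begin{itemize}
\item Show that along a path moving away from the root, the total weight of the edges leading back towards the root must grow at a definite rate (\S\ref{sec:small}). This weight is bounded, so the path is short.
\item Check that the rate is positive whenever the index is at most $6\frac15$ (\S\ref{sec:index}). It follows that the depth is less than 214 times the supertransitivity.
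\item Bound the supertransitivity, by comparing a spectral gap for the principal graph with the arithmetic of twists in the Drinfeld centre (\S\ref{sec:large}).
\end{itemize}
The two estimates on the imbalance in \S\ref{sec:prelim} adapt Jones' quadratic tangles inequality \cite{Jo} and the arguments of Snyder \cite{Sn} and of Liu and Penneys \cite{Pe}. The use of cyclotomicity to remove infinite families of graphs goes back to Asaeda-Yasuda \cite{AY}, and was developed in \cite{CMS,CG}. Those papers treat graphs of a prescribed shape, which we do not have here. We rely on the existing, computer assisted, classifications for index at most $5\frac14$ and for the 1-supertransitive case. Everything else can be checked by hand.

\section{Preliminary calculations}
\label{sec:prelim}

Throughout, $P$ is an irreducible subfactor planar algebra with modulus $\delta>2$. We assume that $P_{k,\pm}=TL_k$ for $k<n$, that $P_{n,\pm}\neq TL_n$, and that $n\geq3$. Put $\beta=[n+1]/[n]$.

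We write $\Tr$ for the unnormalized trace, and $\tr_L$, $\tr_R$ for the operations of closing off the leftmost or rightmost strand. Inner products are linear in the second variable. Let $\cup_L$ and $\cup_R$ be the maps from $n-1$ strands to $n+1$ strands which add a cup on the left or on the right. For $x\in P_{n,\pm}$ define $\hat x$, and the one click rotation $\cF(x)\in P_{n,\mp}$, by
\begin{equation}
\label{eq:hat}
\hat x=(x\otimes 1)\cup_R=(1\otimes \cF(x))\cup_L .
\end{equation}
The map $\cF$ is unitary, $\cF(x)^*=\cF^{-1}(x^*)$, and
\begin{equation}
\label{eq:hat2}
\hat x^*\hat y=\tr_R(x^*y),\qquad \tr_R(\hat x\hat y^*)=xy^*,\qquad \tr_L(\hat x\hat y^*)=\cF(x)\cF(y)^*.
\end{equation}
Let $E_i$ denote the usual Temperley-Lieb generators, with $E_i^2=\delta E_i$. We need Wenzl's recursion for the Jones-Wenzl idempotents, and its expanded form from \cite{FK,MoJW}:
\begin{align}
\jw{n+1}&=\jw n\otimes 1-\beta^{-1}(\jw n\otimes1)E_n(\jw n\otimes 1) \label{eq:wenzl}\\
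&=\sum_{i=1}^{n+1}(-1)^{n+1-i}\frac{[i]}{[n+1]}\,E_iE_{i+1}\cdots E_n\,(\jw n\otimes 1). \label{eq:FK}
\end{align}
In particular the coefficient of $E_1\cdots E_{n-1}$ in $\jw n$ is $(-1)^{n-1}/[n]$.

Let $\cA_\pm=\jw nP_{n,\pm}\jw n$, with the trace $\tau=\Tr/[n+1]$ and the inner product $\langle x,y\rangle=\tau(x^*y)$. This algebra is a sum of matrix algebras indexed by the vertices at depth $n$. Since $P_{n-1,\pm}=TL_{n-1}$,
\begin{equation}
\label{eq:partial}
\tr_L(x)\text{ and }\tr_R(x)\text{ both equal }\beta\,\tau(x)\jw{n-1}\qquad\text{for }x\in\cA_\pm .
\end{equation}
Hence $W_\pm=\ker\tau\subset\cA_\pm$ is exactly the space of lowest weight vectors, those killed by every cap. It has dimension $a\geq1$, and $\cF$ maps $W_\pm$ unitarily onto $W_\mp$.

For an orthonormal basis $S_1,\dots,S_a$ of $W_\pm$, put
$$Z_\pm=\sum_j S_j^*S_j-a\jw n=\sum_j S_jS_j^*-a\jw n .$$
This is a self-adjoint element of $W_\pm$, and does not depend on the basis. (The two sums agree because the $S_j^*$ also form an orthonormal basis.) Comparing with a basis of matrix units, we see that $Z_++(a+1)\jw n$ is the scalar $m_i[n+1]/d_i$ on the $i$-th block of $\cA_+$, and similarly for $Z_-$. So the imbalances of Equation \eqref{eq:imbalance} are $I_\pm=\|Z_\pm\|^2/a$. We also define
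$$C=\frac{(-1)^n}{a}\re\langle \cF(Z_+),Z_-\rangle .$$
As $Z_\pm$ are self-adjoint, $C$ is unchanged when the two shadings are exchanged.

\begin{lem}
\label{lem:C}
We have $|C|\leq\sqrt{I_+I_-}$. When $n$ is odd $I_+=I_-$, and when $n=3$ we have $C\leq I_+/2$.
\end{lem}
\begin{proof}
The first claim is the Cauchy-Schwarz inequality. For odd $n$ the rotation $\cF^n$ is a trace preserving $*$-anti-isomorphism $\cA_+\to\cA_-$, so $\cF^n(Z_+)=Z_-$. For $n=3$ this gives $aC=-\re\langle Z_+,\cF^2(Z_+)\rangle$, and the eigenvalues of the unitary $\cF^2$ are cube roots of unity.
\end{proof}

\begin{lem}
\label{lem:J}
We have $a[n]\leq[n+2]$, and
$$I_++I_-\leq J(n,a):=\big(\{n+1\}+2\big)\Big(\frac1{[n]}-\frac a{[n+2]}\Big).$$
\end{lem}
\begin{proof}
Write $g=\jw{n+1}$. In this proof the norm on $P_{n+1,+}$ is the one given by $\Tr$. Take an orthonormal basis $S_j$ of $W_+$ and let $T=\sum_j\hat S_j\hat S_j^*$. By Equations \eqref{eq:hat2} and \eqref{eq:partial}, $\hat S_i^*\hat S_j$ is $\beta\jw{n-1}$ for $i=j$ and zero otherwise. Also $g\hat S=\hat S$ for all $S\in W_+$. So $T/\beta$ is a subprojection of $g$ with trace $a[n]$. This proves the first claim, and shows that the component $T_0$ of $T$ orthogonal to $g$ has
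$$\|T_0\|^2=\beta^2a[n]\Big(1-\frac{a[n]}{[n+2]}\Big).$$

Let $y_0=Z_+\otimes1$, $y_1=1\otimes Z_-$ and $y=g(y_0+y_1)g$. Then $\Tr(y)=0$. Equation \eqref{eq:hat2} gives $\tr_R(T)=a\jw n+Z_+$ and $\tr_L(T)=a\jw n+Z_-$, so
$$\Tr(T_0y)=\Tr(Ty)=[n+1]\,a\,(I_++I_-).$$

It remains to find $\|y\|$. Equation \eqref{eq:wenzl} gives $y_0gy_0=y_0^2-\beta^{-1}\hat Z_+\hat Z_+^*$, whence
$$\Tr(gy_0gy_0)=\big([n+2]-[n]\big)\|Z_+\|^2=\{n+1\}\,aI_+ .$$
By reflection $\Tr(gy_1gy_1)=\{n+1\}aI_-$. For the cross term, note that $y_1E_i=0$ for $i\geq2$, and that $E_1\cdots E_n=\cup_L\cup_R^*$. With $U=\cF^{-1}(Z_-)$, Equation \eqref{eq:FK} gives
$$y_1gy_0=y_1y_0+\frac{(-1)^n}{[n+1]}\,\hat U\hat Z_+^* .$$
The first term has trace zero. The trace of the second term has real part $aC$, and this term is fixed by left multiplication by $g$. Thus $\re\Tr(y_1gy_0)=aC$. Since $\Tr(gy_1y_0)$ is the complex conjugate of $\Tr(y_1gy_0)$, we get $\re\Tr(gy_1gy_0)=2aC$. Altogether
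$$\|y\|^2=a\big(\{n+1\}(I_++I_-)+4C\big)\leq a\big(\{n+1\}+2\big)(I_++I_-).$$
The lemma now follows from $\Tr(T_0y)^2\leq\|T_0\|^2\|y\|^2$.
\end{proof}

When $a=1$, both graphs begin with a triple point. Let $r_\pm\geq1$ be the ratio of the two dimensions at depth $n$, so that $I_\pm=r_\pm+r_\pm^{-1}-2$.

\begin{lem}
\label{lem:triple}
If $a=1$, then $r_\pm\leq [n+2]/[n]$ and $\sqrt{r_+r_-}\leq([n+1]+1)/[n]$.
\end{lem}
\begin{proof}
Let $p$ be a minimal projection of $\cA_+$ with $\tau(p)=1/(1+r_+)$. Let $S_\pm\in W_\pm$ be a self-adjoint unit vector with eigenvalues $\sqrt{r_\pm}$ and $-1/\sqrt{r_\pm}$, chosen so that $p=\tau(p)(\jw n+\sqrt{r_+}\,S_+)$. Since $\hat p^*\hat p=\beta\tau(p)\jw{n-1}$ and $(p\otimes1)\hat p=\hat p$, we have
$$\hat p\hat p^*\leq\beta\tau(p)\,(p\otimes 1).$$
Taking traces gives $[n]\leq\delta[n+1]\tau(p)$, which is the bound on $r_+$. The bound on $r_-$ is the same.

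Applying $\tr_L$ instead shows that the operator norm of $\cF(p)$ is at most $\beta\tau(p)$. Now $\cF(S_+)=\sigma S_-$ with $|\sigma|=1$, and the only diagram in $\jw n$ which rotates to the identity is $E_1\cdots E_{n-1}$. Therefore
$$\jw n\cF(p)\jw n=\tau(p)\Big(\frac{(-1)^{n-1}}{[n]}\jw n+\sigma\sqrt{r_+}\,S_-\Big).$$
The eigenvalue $\sqrt{r_-}$ of $S_-$ gives $\sqrt{r_+r_-}-1/[n]\leq\beta$.
\end{proof}

\section{When the imbalance is small}
\label{sec:small}

Let $\Gamma$ be the principal graph, and $d(Y)$ the dimension of a vertex $Y$. For an oriented edge $e$ we write $t(e)$ for its target and $\bar e$ for its reverse.

We use the embedding theorem of \cite{JP,MW} in the following form. Let $H_k(Y,Y')$ be the Hilbert space with orthonormal basis the paths of length $k$ from $Y$ to $Y'$. The algebra $P_{k,\epsilon}$ acts on it, where $\epsilon$ is $+$ for even $Y$ and $-$ for odd $Y$. The elements $x\otimes1$ and $1\otimes x$ act as $x$ on the initial and final parts of a path. A cup at a vertex $v$ of a path inserts
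\begin{equation}
\label{eq:cup}
\sum_{e\text{ leaving }v}\sqrt{\frac{d(t(e))}{d(v)}}\;e\bar e ,
\end{equation}
and caps are the adjoints of cups. Finite depth plays no role in this. Indeed $H_k(Y,Y')$ is $\Hom(Y',Y\otimes X\otimes\overline X\otimes\cdots)$, where $X$ is the generating bimodule or its dual, and \eqref{eq:cup} is Frobenius reciprocity.

Each step of a path either ascends, increasing the depth by one, or descends. Put
$$b(Y)=\sum_{\substack{e\text{ descending}\\ \text{from }Y}}\frac{d(t(e))}{d(Y)},\qquad u(Y)=\sum_{\substack{e\text{ ascending}\\ \text{from }Y}}\frac{d(t(e))}{d(Y)},\qquad\kappa=\frac{[n-2]}{[n-1]} .$$
Thus $b(Y)+u(Y)=\delta$. A path all of whose steps ascend is killed by every cap, and so is fixed by the Jones-Wenzl idempotent.

\begin{lem}
\label{lem:growth}
Let $\gamma$ be an ascending path of length $n-1$ from $Y$ to $Y'$, and let $\epsilon$ be the shading of $Y$. Then
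$$b(Y')-b(Y)\geq\frac{[n-1]}{[n]}-\frac14\Big(I_{-\epsilon}\big(u(Y)-\kappa\big)+I_\epsilon\big(b(Y')-\kappa\big)+\frac{2C}{[n-1]}\Big).$$
\end{lem}
\begin{proof}
Every path of length $n+1$ from $Y$ to $Y'$ has exactly one descending step. Write $1=\Pi_L+\Pi_0+\Pi_R$ on $H_{n+1}(Y,Y')$, where the three projections correspond to this step being the first, an interior step, or the last. For $0\leq i\leq n-1$ let $\cup_i\gamma$ be the result of inserting a cup at the $i$-th vertex of $\gamma$, so that $\cup_0=\cup_L$ and $\cup_{n-1}=\cup_R$. Put
$$V_L=\Pi_L\cup_0\gamma,\qquad V_i=\Pi_0\cup_i\gamma,\qquad V_R=\Pi_R\cup_{n-1}\gamma .$$
Then $\cup_0\gamma=V_L+V_0$ and $\cup_{n-1}\gamma=V_{n-1}+V_R$, while $\cup_i\gamma=V_i$ for the other $i$. Define linear functionals on $\cA_{-\epsilon}$ and $\cA_\epsilon$ respectively by
$$\omega_L(x)=\langle V_L,(1\otimes x)V_L\rangle,\qquad \omega_R(x)=\langle V_R,(x\otimes1)V_R\rangle .$$
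The last $n$ steps of each path in $V_L$ ascend, as do the first $n$ steps of each path in $V_R$. Hence $\omega_L(\jw n)=b(Y)$ and $\omega_R(\jw n)=u(Y')$.

Let $S\in W_\epsilon$ be a unit vector, and put $S'=\cF(S)$ and $\psi=\hat S\gamma$. By Equations \eqref{eq:hat2} and \eqref{eq:partial}, $\|\psi\|^2=\beta$. The operator $1\otimes S'$ preserves the first edge of a path, and $S\otimes1$ preserves the last. So the two expressions in Equation \eqref{eq:hat} give $\Pi_L\psi=(1\otimes S')V_L$ and $\Pi_R\psi=(S\otimes1)V_R$. Therefore
\begin{equation}
\label{eq:pythagoras}
\beta=\omega_L(S'^*S')+\omega_R(S^*S)+\|\Pi_0\psi\|^2 .
\end{equation}

We next estimate the last term. As $S$ is a lowest weight vector, $\psi$ is orthogonal to each $\cup_i\gamma$, and so
$$\langle V_0,\psi\rangle=-\omega_L(S'),\qquad\langle V_{n-1},\psi\rangle=-\omega_R(S),\qquad \langle V_i,\psi\rangle=0\quad(0<i<n-1).$$
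For $i\neq j$ we have $\langle V_i,V_j\rangle=\langle\cup_i\gamma,\cup_j\gamma\rangle$, which is $1$ when $|i-j|=1$ and $0$ otherwise. The diagonal entries of this Gram matrix are $u(Y),\delta,\dots,\delta,b(Y')$. Given scalars $x$ and $y$, let
$$\eta=\sum_{i=0}^{n-1}c_iV_i,\qquad c_i=(-1)^i\,\frac{x[n-1-i]+(-1)^{n-1}y[i]}{[n-1]} .$$
Then $c_0=x$, $c_{n-1}=y$, and $c_{i-1}+\delta c_i+c_{i+1}=0$ for $0<i<n-1$. Only the first and last rows of the Gram matrix contribute to the norm, and we find
$$\|\eta\|^2=|x|^2\big(u(Y)-\kappa\big)+|y|^2\big(b(Y')-\kappa\big)+\frac{2(-1)^n\re(\bar xy)}{[n-1]} .$$
Expanding $\|\Pi_0\psi-\eta\|^2\geq0$ gives
\begin{equation}
\label{eq:middle}
\|\Pi_0\psi\|^2\geq-2\re\big(\bar x\,\omega_L(S')+\bar y\,\omega_R(S)\big)-\|\eta\|^2 .
\end{equation}

Now let $S$ run over an orthonormal basis $S_j$ of $W_\epsilon$, so that $S_j'$ runs over an orthonormal basis of $W_{-\epsilon}$. Choose the scalars $x_j$ and $y_j$ so that
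$$\sum_j\bar x_jS'_j=\tfrac12Z_{-\epsilon},\qquad\sum_j\bar y_jS_j=\tfrac12Z_\epsilon .$$
Then $\sum|x_j|^2=aI_{-\epsilon}/4$, $\sum|y_j|^2=aI_\epsilon/4$ and $(-1)^n\re\sum\bar x_jy_j=aC/4$. Sum Equation \eqref{eq:pythagoras} over $j$. Its first two terms contribute
$$a\,b(Y)+a\,u(Y')+\omega_L(Z_{-\epsilon})+\omega_R(Z_\epsilon).$$
The linear terms of Equation \eqref{eq:middle} contribute $-\omega_L(Z_{-\epsilon})-\omega_R(Z_\epsilon)$, so the unknown functionals cancel. Dividing by $a$, we are left with
$$\beta\geq b(Y)+u(Y')-\frac14\Big(I_{-\epsilon}\big(u(Y)-\kappa\big)+I_\epsilon\big(b(Y')-\kappa\big)+\frac{2C}{[n-1]}\Big).$$
Finally $u(Y')=\delta-b(Y')$ and $\delta-\beta=[n-1]/[n]$.
\end{proof}

Define
$$\Theta=\frac{[n]}{8[n-1]^2}\Big(\{n-1\}(I_++I_-)+4C\Big).$$

\begin{prop}
\label{prop:depth}
If $\Theta<1$, then $\Gamma$ is finite. More precisely, if $\Gamma$ has a vertex at depth $2j(n-1)$, then
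$$j\leq\frac{\delta\,(4+I_-)\,[n]}{8\,[n-1]\,(1-\Theta)} .$$
\end{prop}
\begin{proof}
Take an ascending path from the root to this vertex. Let $Y_k$ be its vertex at depth $k(n-1)$, with shading $\epsilon_k$, and put $I(k)=I_{-\epsilon_k}$. Then $I_{\epsilon_k}=I(k+1)$: for even $n$ the shadings alternate, and for odd $n$ we have $I_+=I_-$. In both cases $I(k)+I(k+1)=I_++I_-$. Set
$$B_k=b(Y_k)+\tfrac14I(k)\big(b(Y_k)-\kappa\big).$$
Since $u=\delta-b$ and $\delta-2\kappa=\{n-1\}/[n-1]$, Lemma \ref{lem:growth} says that
$$B_{k+1}-B_k\geq\frac{[n-1]}{[n]}-\frac{\{n-1\}I(k)+2C}{4[n-1]} .$$
Adding two consecutive inequalities gives $B_{k+2}-B_k\geq2(1-\Theta)[n-1]/[n]$. On the other hand $B_{2j}-B_0=(1+I_-/4)\,b(Y_{2j})\leq(1+I_-/4)\,\delta$.
\end{proof}

Together with Lemma \ref{lem:C}, this proves the obstruction stated in the introduction.

The condition $\Theta<1$ is sharp. The planar algebra of the standard representation of $SU(N)$, for $N\geq3$, has infinite depth, with $\delta=N$, $n=3$ and $a=1$. Its imbalances are $I_\pm=4N^2/((N^2-1)(N^2-4))$. Its rotational eigenvalue is $1$, so $C=-I_+$, and therefore $\Theta=1$.

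\section{When the index is at most $6\frac15$}
\label{sec:index}

\begin{prop}
\label{prop:numerics}
If $4<\delta^2\leq6\frac15$, then $\Theta<0.96$, and the depth of $\Gamma$ is less than $214(n-1)$.
\end{prop}
\begin{proof}
Write $q=e^h$. For $k\geq1$, the two quantities
$$\frac{[k+1]}{[k]}\qquad\text{and}\qquad\frac{\{k\}+2}{[k]}=2\sinh(h)\coth(kh/2)$$
increase with $q$ and decrease with $k$. It follows that
$$J(n,a)=\frac{\{n+1\}+2}{[n+1]}\cdot\frac{[n+1]}{[n]}\cdot\Big(1-\frac{a[n]}{[n+2]}\Big),$$
which is nonnegative, increases with $q$ and decreases with $n$ and $a$. The bounds in Lemma \ref{lem:triple} also increase with $q$, since $([n+1]+1)/[n]=\sinh((n+2)h/2)/\sinh(nh/2)$.

At $\delta^2=6.2$ we have $\delta<2.49$ and
$$[3]=5.2,\quad[4]=4.2\,\delta,\quad[5]=20.84,\quad[6]=16.64\,\delta,\quad[7]=82.328 .$$
So throughout our range,
$$J(3,1)<2.55,\qquad J(3,2)<1.7,\qquad J(4,2)<1.57,\qquad J(5,1)<2.276 .$$
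Lemmas \ref{lem:C} and \ref{lem:J} give
\begin{equation}
\label{eq:crude}
\Theta\leq\frac18\cdot\frac{[n]}{[n-1]}\cdot\frac{\{n-1\}+2}{[n-1]}\cdot J(n,a),
\end{equation}
and the right hand side again increases with $q$ and decreases with $n$ and $a$. There are four cases.

If $n\geq5$, Equation \eqref{eq:crude} gives $\Theta<0.4202\cdot2.276<0.96$.

If $n=4$ and $a\geq2$, it gives $\Theta<0.482\cdot1.57<0.76$.

If $n=4$ and $a=1$, Lemma \ref{lem:triple} gives $r_\pm<4$ and $r_+r_-<4.4$. The coefficient of $I_++I_-$ in $\Theta$ is $\delta^2(\delta^2-2)(\delta^2-3)/(8(\delta^2-1)^2)$, which increases with $\delta$ and is less than $0.386$. The coefficient of $C$ is $[4]/(2[3]^2)$, which is less than $1/4$ because $[2][4]=[3]^2-1$. Write $r_+$ and $r_-$ as $e^{2s}$ and $e^{2t}$ in some order, with $s\geq t\geq0$. Then
\begin{align*}
\Theta&\leq0.386\,(I_++I_-)+0.25\sqrt{I_+I_-}\\
&=1.544\big(\cosh(s+t)\cosh(s-t)-1\big)+0.5\big(\cosh(s+t)-\cosh(s-t)\big).
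\end{align*}
This expression increases with $s$ and with $t$, and for fixed $s+t$ it increases with $s-t$. So it is at most its value at $e^{2s}=4$, $e^{2t}=1.1$, which is less than $0.91$.

If $n=3$, Lemma \ref{lem:C} gives $4C\leq I_++I_-$, so
$$\Theta\leq\frac{(\delta^2-1)^2}{8\delta^2}(I_++I_-)\leq0.546\,(I_++I_-).$$
For $a\geq2$ we have $I_++I_-\leq J(3,2)<1.7$. For $a=1$ we have $r_+=r_-\leq([4]+1)/[3]<2.21$, so $I_++I_-<1.33$. Either way $\Theta<0.93$.

In all cases $I_-\leq J(3,1)<2.55$ and $[n]/[n-1]\leq[3]/[2]<2.09$. Proposition \ref{prop:depth} now gives $j<2.49\cdot6.55\cdot2.09/0.32<107$.
\end{proof}

\section{When the supertransitivity is large}
\label{sec:large}

\begin{prop}
\label{prop:bounded}
Among finite depth planar algebras $P$ as above with $5\frac14\leq\delta^2\leq6\frac15$, the integer $n$ is bounded.
\end{prop}

For the rest of this section we suppose that there is a sequence of such planar algebras with $n\to\infty$ and with $q$ convergent. We omit the subscript for the sequence, and pass to subsequences freely. We will show that the index lies in a cyclotomic field of conductor $o(n)$, and then that this is impossible.

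The first lemma obtains a spectral gap from the positivity of a small Gram matrix, in the spirit of \.Zuk's criterion for property (T) \cite{Zu}.

\begin{lem}
\label{lem:gap}
If for each term of the sequence $\lambda\in(0,\delta)$ is an eigenvalue of $\Gamma$, then $\liminf n(\delta-\lambda)>0$.
\end{lem}
\begin{proof}
Suppose that $n(\delta-\lambda)\to0$. Write $\lambda=t+t^{-1}$ with $t=qe^{-s}>1$, so that $s>0$ and $ns\to0$. Let $\xi$ be a real eigenvector for $\lambda$. Its even and odd parts have the same norm, which we take to be $1$.

Fix a unit vector $S\in W_+$. Consider a loop with vertices $v_i$, $i\in\bbZ/2n$, which goes from an even vertex $v_0$ to $v_n$ along a path $\gamma$, and returns along the reverse of a path $\gamma'$. Give it the weight
$$\frac{d(v_0)\,d(v_n)}{[n+1]}\,\big|\langle\gamma',S\gamma\rangle\big|^2 .$$
By Equations \eqref{eq:hat} and \eqref{eq:cup}, this weight is unchanged if we move the base point back one step and replace $S$ by $\cF(S)$. For $0\leq k<n$, closing off $n-k$ strands of $S^*S$ gives $\frac{[n+1]}{[k+1]}\jw k$, and the same holds for each rotation of $S$. So, for $Y$ of the parity of $i$, the loops with $v_i=Y$ and $v_{i+k}=Y'$ have total weight
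$$\frac{d(Y)\,d(Y')}{[k+1]}\,\operatorname{rank}\big(\jw k\text{ on }H_k(Y,Y')\big).$$
These ranks are the matrix entries of the $k$-th Chebyshev polynomial in the adjacency matrix, which acts on $\xi$ by $(t^{k+1}-t^{-k-1})/(t-t^{-1})$.

Consider the functions $g_i=\xi(v_i)/d(v_i)$ on the weighted set of loops. We have shown that for $0\leq k<n$,
$$\langle g_i,g_{i+k}\rangle=c_k:=\frac{t^{k+1}-t^{-k-1}}{(t-t^{-1})[k+1]} .$$
We do not know the numbers $\langle g_i,g_{i+n}\rangle$. Let $c$ be their average. For an integer $j$ and $\theta=\pi j/n$, the squared norm of $\sum_l e^{\mathrm il\theta}g_l$ is nonnegative, so
\begin{equation}
\label{eq:fourier}
\sum_{|k|<n}c_{|k|}e^{\mathrm ik\theta}+(-1)^jc\geq0 .
\end{equation}
We add two instances of this inequality. In one, $j$ is even and $\theta$ tends to a fixed $\theta_0\in(0,\pi)$. In the other, $j$ is odd and $\theta\to\pi$. The unknown $c$ cancels, so in the sum we may give it any value we like.

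Put $x=e^{-s}$ and $A=(1-q^{-2})/(1-t^{-2})$, so $A\to1$. Then $c_k=Ax^k+\rho_k$, where
$$\rho_k=Ax^k\,\frac{q^{-2k-2}-t^{-2k-2}}{1-q^{-2k-2}},\qquad\frac{\rho_k}{s}\longrightarrow-e_k:=-\frac{2k+2}{q^{2k+2}-1} .$$
The numbers $|\rho_k|/s$, for $k<n$, are dominated by a fixed summable sequence. Take $c=Ax^n$, and use
$$\sum_{|k|<n}x^{|k|}e^{\mathrm ik\theta}+(-1)^jx^n=\frac{(1-x^2)\big(1-(-1)^jx^n\big)}{1-2x\cos\theta+x^2} .$$
As $x^n\to1$, this expression divided by $s$ tends to $0$ in the first instance and to $1$ in the second. So in the limit the sum of the two inequalities \eqref{eq:fourier}, divided by $s$, becomes
$$1-\sum_{k\in\bbZ}e_{|k|}\big(\cos k\theta_0+(-1)^k\big)\geq0 .$$
Letting $\theta_0\to0$ gives $1\geq2e_0=4/(q^2-1)$. But $q^2<4$, since $\delta^2<6\frac14$.
\end{proof}

Let $\zeta_M=e^{2\pi\mathrm i/M}$, and let $\varphi$ be Euler's function.

\begin{lem}
\label{lem:roots}
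Let $z$ be a root of unity, and let $o$ be the order of $z^M$. The average of the conjugates of $z$ over $\bbQ(\zeta_M)$ has absolute value at most $1/\varphi(o)$.
\end{lem}
\begin{proof}
Write $z$ as a product of roots of unity of prime power order. The average is the product of the averages of the factors. The factor at a prime $p\nmid o$ lies in $\bbQ(\zeta_M)$. The factor at a prime $p\mid o$ has average $0$ if $p\mid M$ or $p^2\mid o$, and average $-1/(p-1)$ otherwise.
\end{proof}

The next proof begins with the usual reduction for equidistribution of torsion points, as in \cite{Bi}.

\begin{lem}
\label{lem:conductor}
Along a subsequence, $\delta^2\in\bbQ(\zeta_M)$ for integers $M=o(n)$.
\end{lem}
\begin{proof}
The index of a finite depth subfactor is a cyclotomic integer \cite[Corollary 8.54]{ENO}. Its conjugates are squares of eigenvalues of $\Gamma$, so they lie in $[0,\delta^2]$. By \cite{Lo}, a cyclotomic integer whose conjugates are bounded by a fixed constant is a sum of a bounded number of roots of unity. So along a subsequence we can write $\delta^2=\Phi(z)$. Here $\Phi$ is a fixed Laurent polynomial in $m\geq0$ variables, with coefficients in some $\bbZ[\zeta_{M_0}]$, and $z$ is a varying $m$-tuple of roots of unity. Choose the subsequence and $\Phi$ so that $m$ is as small as possible. If $m=0$ we are finished.

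By minimality the exponents of $\Phi$ span a lattice of rank $m$. Moreover, for each nonzero $k\in\bbZ^m$ the order of the monomial $z^k$ tends to infinity. Otherwise, for some primitive $k$, $z^k$ would be constant along a subsequence, and a monomial change of variables would eliminate a variable.

Let $\sigma$ be an automorphism of $\overline\bbQ$. By Lemma \ref{lem:roots} and Weyl's criterion, the conjugates of $\sigma(z)$ over $\bbQ(\zeta_{M_0})$ become equidistributed in the unit torus. The values of $\Phi^\sigma$ at these points are conjugates of $\delta^2$. Hence every $\Phi^\sigma$ maps the whole unit torus into $[0,6\frac15]$. In particular the Newton polytope of $\Phi$ is symmetric about the origin.

Suppose that $m\geq2$. Choose a facet of this polytope, on which a linear functional $w\in\bbZ^m$ takes its maximum value $l>0$. Let $\Psi$ be the sum of the terms of $\Phi$ on that facet; there are at least two. For a point $v$ of the unit torus, consider the real trigonometric polynomial $t\mapsto\Phi^\sigma(v_1t^{w_1},\dots,v_mt^{w_m})$ on $|t|=1$. Averaging over multiplication of $t$ by $l$-th roots of unity leaves a constant plus $2\re(\Psi^\sigma(v)t^l)$. This still takes values in $[0,6\frac15]$, so $|\Psi^\sigma(v)|<2$.

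On the other hand, restrict $\Psi$ to a one parameter subgroup on which its exponents remain distinct. Let $\alpha_1$ and $\alpha_2$ be the highest and lowest coefficients. A similar averaging shows that $\sup|\Psi^\sigma|\geq|\sigma(\alpha_1)|+|\sigma(\alpha_2)|$. Since $\alpha_1\alpha_2$ is a nonzero algebraic integer, we can choose $\sigma$ with $|\sigma(\alpha_1\alpha_2)|\geq1$. Then $\sup|\Psi^\sigma|\geq2$, a contradiction.

So $m=1$. Now $\Phi$ is a nonconstant real trigonometric polynomial, and $z$ has order $N\to\infty$. The conjugates of $z$ over $\bbQ(\zeta_{M_0})$ are the $\zeta_N^k$ with $k$ coprime to $N$ and in a fixed class modulo $\gcd(M_0,N)$. By inclusion-exclusion, any interval of length $N^{1/4}$ contains at least $N^{1/4}\varphi(N)/(M_0N)-2^{\omega(N)}$ such $k$, where $\omega(N)$ is the number of primes dividing $N$. This number tends to infinity. Thus arbitrarily many conjugates of $z$ lie within $2\pi N^{-3/4}$ of a point where $\Phi$ attains its maximum. As $\Phi$ takes each value a bounded number of times, the value of $\Phi$ at one of them is a conjugate $\lambda^2\neq\delta^2$ of the index, with
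$$\max\Phi-O(N^{-3/2})\leq\lambda^2<\delta^2\leq\max\Phi .$$
Taking $\lambda>0$, Lemma \ref{lem:gap} gives $N=O(n^{2/3})$. We may take $M=M_0N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Let $\cC$ be the fusion category formed by the even vertices of $\Gamma$, and let $Y=\jw2$, of dimension $D=\delta^2-1$. The Frobenius-Schur indicator $\nu_m(Y)$ is the trace of the rotation on $\Hom(1,Y^{\otimes m})$. For $m<n$ this space lies in Temperley-Lieb. It has a basis indexed by the noncrossing partitions of $m$ points without singletons, and the rotation permutes this basis. Only the partition with a single block is fixed, so
$$\nu_1(Y)=0,\qquad\nu_m(Y)=1\quad(2\leq m<n).$$

Each simple object $V$ of the Drinfeld centre of $\cC$ has a twist $\theta_V$, which is a root of unity by Vafa's theorem. Let $\mu$ be the positive measure on the circle obtained by placing, for each $V$, the mass $d(V)\dim\Hom_\cC(Y,V)/\dim\cC$ at $\theta_V$. It has total mass $D$, and by \cite[Theorem 4.1]{NS},
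$$\int\theta^m\,d\mu=\nu_m(Y)\qquad(m\geq1).$$
So $\mu$ has the same moments of orders $|m|<n$ as the measure
$$\mu_0=(\text{unit mass at }1)+(D-1-2\cos\phi)\,\frac{d\phi}{2\pi},\qquad\theta=e^{\mathrm i\phi}.$$

Take $M$ as in Lemma \ref{lem:conductor}. The dimensions of the simple objects of $\cC$ form the normalized Frobenius-Perron eigenvector of an integer matrix, with eigenvalue $\delta^2$, and so lie in $\bbQ(\zeta_M)$. The group $G=\Gal(\overline\bbQ/\bbQ(\zeta_M))$ therefore fixes all the masses of $\mu$, as well as its moments of orders $|m|<n$. It follows that pushing $\mu$ forward by an element of $G$, acting on roots of unity, does not change these moments. Replacing $\mu$ by its average, we may assume that it is $G$-invariant.

We now estimate the two parts of
\begin{equation}
\label{eq:one}
1=\nu_2(Y)-\nu_1(Y)=\int_{\theta^K\neq1}(\theta^2-\theta)\,d\mu+\int_{\theta^K=1}(\theta^2-\theta)\,d\mu .
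\end{equation}
Here $K=k!\,M$, and $k$ is a constant chosen so that $\varphi(o)>24$ for all $o>k/2$. If $\theta^K\neq1$, then both $\theta^M$ and $\theta^{2M}$ have order greater than $k/2$. By Lemma \ref{lem:roots} and the invariance of $\mu$, the first integral has absolute value at most $2D/24<1/2$.

Since $K=o(n)$, we can choose integers $L\to\infty$ with $K(L-1)+1<n$. The function
$$h(\theta)=|1-\theta|^2\,\Big|\frac1L\sum_{l=0}^{L-1}\theta^{Kl}\Big|^2$$
is a nonnegative trigonometric polynomial of degree less than $n$. It vanishes at $1$, and it equals $|\theta^2-\theta|^2$ when $\theta^K=1$. Therefore
$$\int_{\theta^K=1}|\theta^2-\theta|^2\,d\mu\leq\int h\,d\mu=\int h\,d\mu_0\leq\frac{4(D+1)}{L} .$$
By the Cauchy-Schwarz inequality, the second integral in Equation \eqref{eq:one} tends to zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the theorem]
Consider an irreducible subfactor with index in $(4,6\frac15]$ whose standard invariant is not Temperley-Lieb. If the index is $6$, assume that it has no proper intermediate subfactor.

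For index at most $5\frac14$, the classifications in \cite{JMS,Li,AMP} give a finite list of standard invariants, in which only $A_3*A_4$ and its dual have infinite depth. So suppose that the index exceeds $5\frac14$. By \cite[Theorem 1]{LMP}, a subfactor in this range which is not 2-supertransitive either has index $6$ and an intermediate subfactor, or has one of three finite depth standard invariants of index $3+2\sqrt2$.

We may therefore assume that $n\geq3$. By Proposition \ref{prop:numerics}, both principal graphs have depth less than $214(n-1)$. By Proposition \ref{prop:bounded}, $n$ is bounded by an absolute constant. Each vertex has valence at most $\delta^2$, so there are finitely many possible pairs of principal graphs, and hence finitely many possible fusion rules for the bimodules. By Ocneanu rigidity \cite[Theorem 2.31]{ENO}, these fusion rules are realized by finitely many multi-fusion categories, each of which has at most one unitary structure up to equivalence \cite{Re}. (A quantitative form of this step is given in \cite{HN}.) The standard invariant is determined by such a unitary category together with a simple generating object, so only finitely many standard invariants occur.
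\end{proof}

\end{document}
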